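\documentclass{amsart}
\usepackage{amssymb}
\def\F{\mathbb F_\ell}
\def\oo{\otimes}
\def\Q{\mathsf Q}
\def\cS{\mathcal S}
\def\cP{\mathcal P}
\def\cT{\mathcal T}
\def\fm{\mathfrak m}
\def\et{\mathrm{et}}
\def\St{\mathrm{St}}
\def\gr{\operatorname{gr}}
\def\Hom{\operatorname{Hom}}
\def\Map{\operatorname{Map}}
\def\colim{\operatorname{colim}}
\numberwithin{equation}{section}
\newtheorem{thm}[equation]{Theorem}
\newtheorem{cor}[equation]{Corollary}
\newtheorem{prop}[equation]{Proposition}
\newtheorem{lem}[equation]{Lemma}
\theoremstyle{definition}
\newtheorem{defn}[equation]{Definition}
\newtheorem{ex}[equation]{Example}
\newtheorem{rem}[equation]{Remark}

\begin{document}
\title{Unstable motivic cohomology operations in every bidegree}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine the module of all mod-$\ell$ motivic cohomology operations on
$H^{n,i}$, for every $n$ and $i$, over a field containing a primitive root
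of unity of order $\ell^2$. It is the sum of a free module and an explicit
Bott-torsion module, which is nonzero exactly when $2\le n\le 2i-2$.
For $n\ge 2i-1$ no roots of unity are needed; this proves a conjecture of
Guillou and Weibel.
\end{abstract}
\maketitle

The bistable operations in mod-$\ell$ motivic cohomology were constructed
and classified by Voevodsky \cite{RPO,V11}, and the classification was
extended to all characteristics $\ne\ell$ in \cite{HKO}. Guillou and Weibel
\cite{GW} classified the unstable operations in \'etale cohomology, and on
the motivic groups $H^{n,1}$ and $H^{1,i}$. Their Conjecture 9.3, which makes
precise a suggestion in \cite[3.57]{V11}, describes the operations on
$H^{n,i}$ for $n\ge2i$; they propose no answer for $1<n<2i$.
Our aim is to treat all $n$ and $i$.

Throughout, $\ell$ is a prime invertible in the field $k$, coefficients are
in $\F$, and $H^{*,*}$ stands for $H^{*,*}(k)$. An operation is a natural
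transformation of set-valued functors $H^{n,i}\to H^{p,q}$ on smooth
simplicial schemes. These are the elements of $H^{p,q}(K(i,n))$, where
$K(i,n)=K(\F(i),n)$; we write $\iota$ for the identity operation.
If $k$ contains a primitive $\ell^{th}$ root of unity $\zeta$,
we write $\tau\in H^{0,1}$ for the Bott element $[\zeta]$. In that case
$\tau^{i-n}:K(n,n)\to K(i,n)$ is an equivalence for $n\le i$, by the
Norm Residue Theorem \cite{V-MC/l}. Since $K(0,n)$ is a constant simplicial
sheaf, only the range $1\le i\le n$ needs attention.

Our main result is Theorem \ref{main}, which assumes that
$\mu_{\ell^2}\subset k$. It identifies the cohomology of $K(i,n)$ with that
of an explicit tensor product of elementary Tate motives. It follows
(Corollary \ref{classify}) that the module of all operations on $H^{n,i}$ is
\[
\bigoplus_\mu H^{*,*}\cdot\mu\ \oplus\ \cT .
\]
Here $\mu$ runs over the simple monomials in the operations $\theta_I$,
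$e(I)\le n$, of Definition \ref{def:I} below. The summand $\cT$ consists of
the operations which vanish in \'etale cohomology. It is a sum of cyclic
modules $H^{*,*}/\tau^d$, and we determine all their bidegrees and exponents.

In Section \ref{sec:any}, we show that for $n\ge2i-1$ the monomials $\mu$
form a basis over every field, and we deduce the conjecture of Guillou and
Weibel. In Section \ref{sec:22}, we show that Theorem \ref{main} is false
over every field which contains $\zeta$ but not $\mu_{\ell^2}$.
When $\mu_{\ell^2}\not\subset k$ and $i\le n\le2i-2$, we determine only the slices
of the motive of $K(i,n)$. We also do not determine the products involving
$\cT$.

The proof uses the Pontryagin product. In Section \ref{sec:adic} we filter
the motive of $K(i,n)$ by powers of the augmentation ideal; the associated
graded object is a free $E_\infty$-algebra. Its generators are constructed in
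Section \ref{sec:stable}, using circle products as in \cite{RW}.
They cancel against Dyer--Lashof operations, in the pattern of Priddy's Koszul
complexes \cite{Priddy}, by a differential which is due to Kuhn and McCarty
\cite{KM} for $\ell=2$ (Section \ref{sec:delta}). Motivically the
cancellation takes place only up to a power of $\tau$. The main new step,
in Section \ref{sec:Bott}, finds this power.

Bachmann and Hopkins \cite{BH} have recently determined the motives of the
spaces $K(\mathbb Z_{(\ell)}(i),2i)$ in characteristic $\ell$, the case
excluded here. They also refer to a calculation of theirs, in characteristic
zero, of the homology modulo $\tau$ of motivic Eilenberg--Mac\,Lane spaces.
We have not seen that calculation. It may overlap with our results for
$n\ge2i$, and with our description of the slices.

\medskip
We end with the indexing used in the paper, which is the same for all primes.

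\begin{defn}\label{def:I}
For $a=2s+\epsilon$ with $\epsilon\in\{0,1\}$, set $\St^a=\beta^\epsilon P^s$
(this is $Sq^a$ if $\ell=2$) and $a^*=2(\ell s+\epsilon)$. A sequence
$I=(a_1,\dots,a_m)$ of positive integers $a_j=2s_j+\epsilon_j$ is
{\it admissible} if $a_j\ge a_{j+1}^*$ for $j<m$. The letter $I$ always
denotes an admissible sequence, possibly empty. We write $|I|$ for the degree
of $\St^I=\St^{a_1}\cdots\St^{a_m}$, and $I'$ for $(a_2,\dots,a_m)$.
The {\it excess} is $e(I)=a_1-|I'|$, with $e(\emptyset)=0$. Thus
$a_1^*=|I|+e(I)$.

Given $i\ge1$, define the {\it weight} $w(I)$ and the {\it defect} $d(I)$ by
$w(\emptyset)=i$ and
\[
w(I)=w(I')+(\ell-1)\min\{s_1,w(I')\},\qquad d(I)=\ell\,w(I')-w(I).
\]
Let $P^s_V$ be Voevodsky's operation, which adds $s(\ell-1)$ to the weight,
and let $P^s$ be the operation of \cite[4.3]{GW}, which multiplies the weight
by $\ell$. Define $\theta_I\in H^{n+|I|,w(I)}(K(i,n))$ by
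$\theta_\emptyset=\iota$ and
\[
\theta_I=\beta^{\epsilon_1}P_V^{s_1}\theta_{I'}\ \text{ if } s_1<w(I'),\qquad
\theta_I=\beta^{\epsilon_1}P^{s_1}\theta_{I'}\ \text{ if } s_1\ge w(I').
\]
A monomial is {\it simple} if each exponent is $<\ell$, and is $\le1$ on
elements of odd degree.
\end{defn}

Over $\bar k$, the image of $\theta_I$ in \'etale cohomology is $\St^I\iota$;
see \cite[4.4, 4.9.1]{GW} and \cite{BJ}. By the theorem of Cartan and Serre
\cite{Cartan}, the simple monomials in the $\St^I\iota$ with $e(I)\le n$ form
a basis of $H^*(K(\F,n))$, while $\St^I\iota=0$ if $e(I)>n$. The motivic
operation need not vanish in the latter case. For example, we will see that
$\beta P_V^1$ is nonzero on $H^{2,2}$.

\section{Tate motives and Kudo's Theorem}\label{sec:Tate}

We work in the stable $\infty$-category $DM$ of motives with coefficients in
$\F$, and ``algebra'' always means $E_\infty$-algebra. The spaces $K(i,n)$ and
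their motives commute with extension of the ground field \cite[\S2]{HKO},
so we may carry out our constructions over a perfect subfield.

A {\it cell} is a motive $\F(w)[p]$, and a {\it Tate motive} is an object of
the localizing subcategory generated by the cells with $w\ge0$. A motive is
{\it $j$-effective} if it is in the localizing subcategory generated by the
$M(U)(j)$ with $U$ smooth; its cohomology then vanishes in weights $<j$.
A {\it slice equivalence} is a map whose cone is $j$-effective for all $j$.
It induces an isomorphism on motivic cohomology over every extension of $k$.

\begin{lem}\label{descent}
Let $X'\to X\to T$ be a triangle in which $X'$ is $j$-effective and $T$ is a
Tate motive. If $H^{*,q}(X_{\bar k})=0$ for all $q<j$, then $X$ is
$j$-effective.
\end{lem}

\begin{proof}
We may assume that $X=T$. Suppose that $T$ is generated by cells of weight
$\ge w$. Since $H^{*,0}=\F$ and $H^{*,q}=0$ for $q<0$, there is a triangle
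$T'\to T\to V\oo\F(w)$, where $T'$ is generated by cells of weight $>w$ and
$V$ is a complex of vector spaces. The group $H^{*,w}(T_{\bar k})$ is dual to
$H_*V$, so $V\simeq0$ if $w<j$. Now use induction on $w$.
\end{proof}

Assume for the rest of this section that $\zeta\in k$. Set
$H_{p,w}(X)=\Hom(\F(w)[p],X)$; multiplication by $\tau$ lowers $w$ by one.
The {\it \'etale class} of an element of $H_{p,w}(X)$ is its image in
$H^\et_p(X)=\colim_{w\to-\infty}H_{p,w}(X_{\bar k})$.

There are no negative Ext groups between the $\F(w)$, and the symmetry of
$\F(1)^{\oo2}$ is trivial. Hence there is a symmetric monoidal,
colimit-preserving functor from the derived category of graded
$\F[\tau]$-modules to $DM$, sending the free modules of rank one to the
$\F(w)$. Over $\bar k$ we have $H^{*,*}=\F[\tau]$, and this functor is fully
faithful.

\begin{defn}\label{def:C}
Let $Y(p,w,d)$ be the cone of $\tau^d:\F(w)[p-1]\to\F(w+d)[p-1]$. Since
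$\tau$ is injective on $H^{*,*}$, the cohomology of $Y(p,w,d)$ is
$H^{*,*}/\tau^d$, on a generator of bidegree $(p,w)$. If $p$ is odd, set
\[
\Lambda(p,w)=\F\oplus\F(w)[p],\qquad
C(p,w,d)=\F\oplus\bigoplus_{m\ge0}Y(p,w,d)\oo X^{\oo m},
\]
where $X=\F(w+d)[p-1]$. If $p$ is even, set
$\Lambda(p,w)=\bigoplus_{j=0}^{\ell-1}\F(jw)[jp]$ and
\[
C(p,w,d)=\F\oplus\bigoplus_{m\ge0}
\Bigl(Y\bigl(\ell p-1,\ell w+d,(\ell-1)d\bigr)\oplus
\bigoplus_{j=1}^{\ell-1}Y(jp,jw,d)\Bigr)\oo U^{\oo m},
\]
where $U=\F(\ell w+\ell d)[\ell p-2]$. Note that $C(p,w,0)\simeq\F$.
\end{defn}

Write $D_jV=(V^{\oo j})_{h\Sigma_j}$, so that $\bigoplus_j D_jV$ is the free
algebra on $V$. For $b=2s-\epsilon$, let $\Q^b$ denote the Dyer--Lashof
operation $\beta^\epsilon Q^s$ (or $Q^b$ if $\ell=2$). For $j\ge0$, set
$\Q_jz=\Q^{|z|+j}z$. Then
\begin{equation}\label{degree}
|\Q_jz|=\ell|z|+(\ell-1)j+(\ell-2)\epsilon,\qquad
\epsilon\in\{0,1\},\quad\epsilon\equiv|z|+j\pmod 2 .
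\end{equation}
For $J=(j_1,\dots,j_m)$ we write $\Q_J=\Q_{j_1}\cdots\Q_{j_m}$.
We use the following facts about a complex $V$ of vector spaces
\cite[I.1, I.4]{CLM}.
\begin{enumerate}
\item[(Q1)] The $\Q^b$ are additive and commute with suspension up to sign.
If $|z|$ is even or $\ell=2$, then $\Q_0z=z^\ell$.
\item[(Q2)] Let $v$ run over a basis of $H_*V$, and $J$ over the nondecreasing
sequences (including $\emptyset$). The $\Q_Jv$ form a basis for the space $\cP$ of
elements of $H_*(\bigoplus D_jV)$ which are primitive for the coproduct induced by
$V\to V\oplus V$. The simple monomials in any homogeneous basis of $\cP$ form a
basis of $H_*(\bigoplus D_jV)$.
\item[(Q3)] If $j>j'$, the Adem relations express $\Q_j\Q_{j'}z$ in terms of
the $\Q_a\Q_bz$ with $a<j$. Hence any $\Q_Jz$ is a combination of $\Q_Lz$ with
$L$ nondecreasing, of the same length as $J$, and $L\le J$ in the lexicographic
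order from the left.
\end{enumerate}
The $\Q_j$ act on $H_{*,*}$ of any algebra in $DM$. They multiply weights by
$\ell$, and $\Q_j(\tau z)=\tau^\ell\Q_jz$.

Let $A$ be an algebra in $DM$ with a decreasing multiplicative filtration.
A {\it pair} of type $(p,w,d)$ in $A$ is a map $\F(w+d)[p-1]\to F^bA$,
together with a nullhomotopy of $\tau^d$ times this map in $F^aA$, for some
$a<b$. This is the same as a filtered map $Y(p,w,d)\to A$, with the two cells placed in
filtrations $a$ and $b$. The cells define classes $y\in H_{p,w}(\gr^aA)$ and
$x\in H_{p-1,w+d}(\gr^bA)$, the {\it symbols} of the pair.

The next result is a filtered form of Kudo's Theorem; compare \cite[3.4]{May}
and \cite[6.5]{GW}. In it we ignore nonzero scalars.

\begin{thm}\label{Kudo}
Suppose given a pair of type $(p,w,d)$ in $A$, with symbols $y$ and $x$.
\begin{enumerate}
\item For each $j\ge0$, there is a pair of type $(|\Q_jy|,\ell w,\ell d)$ with
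symbols $\Q_jy$ and $\Q_{j+1}x$.
\item There is a filtration on $C=C(p,w,d)$ and a filtered map $C\to A$, such
that $\gr C$ is a sum of cells mapping to the simple monomials in
$y,x,\Q_0x,\Q_0^2x,\dots$.
\end{enumerate}
\end{thm}

\begin{proof}
Consider the complex $Y$ of bigraded $\F[z]$-modules with basis $y,x$ and
$\partial y=zx$, where $y$ and $x$ have bigrades $(1,0)$ and $(0,1)$. As above,
there is a symmetric monoidal functor taking $Y$ to the filtered motive
$Y(p,w,d)$. So it suffices to decompose the complexes $D_jY$.

They are of finite type and become acyclic when $z$ is inverted. Thus each is a
sum of complexes $\partial y'=z^cx'$ with $c\ge1$, whose generators form a basis of
$H_*(D_jY/z)$. If $p$ is even and $1\le j<\ell$, this basis is $y^j,y^{j-1}x$.

For $D_\ell Y$ the basis consists of the $\Q_jy$, the $\Q_jx$, and one mixed
monomial: $yx^{\ell-1}$ if $p$ is odd, and $y^{\ell-1}x$ if $p$ is even.
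By their bigrades, the $\Q_jy$ must be sources and the $\Q_jx$ must be targets.
The only possible source in degree $|\Q_0x|+1$ is the mixed monomial, so it is
matched with $\Q_0x$. Comparing degrees, $\Q_jy$ is then matched with
$\Q_{j+1}x$. The exponents $c$ are determined by the bigrades. This proves (1).

If $p$ is odd, we get (2) by multiplying the given pair by the powers of its
cycle $x$. If $p$ is even, we multiply the pairs $(y^j,y^{j-1}x)$, $1\le j<\ell$, and
$(y^{\ell-1}x,\Q_0x)$ by the powers of the cycle $\Q_0x$.
\end{proof}

\section{The adic filtration}\label{sec:adic}

Every non-unital algebra $B$ has an {\it adic filtration}
$B=F^1B\leftarrow F^2B\leftarrow\cdots$; see \cite{HH,KP,BM}. The functor $F^\bullet$ is
left adjoint to the functor $G^\bullet\mapsto G^1$ on positively filtered
non-unital algebras. On the free algebra $\bigoplus_{m\ge1}D_mV$, we have
$F^j=\bigoplus_{m\ge j}D_mV$. Resolving $B$ by free algebras gives the following
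properties, in which $\Sigma$ is the bar construction.
\begin{enumerate}
\item[(F1)] $\gr B$ is the free algebra on $\gr^1B=\colim_r(\Sigma^rB)[-r]$.
In particular, $\gr^jB=D_j(\gr^1B)$.
\item[(F2)] If $B$ is a 1-effective motive, then $F^jB$ is $j$-effective.
\end{enumerate}

Let $B(i,n)$ be the reduced motive of $K(i,n)$, with the Pontryagin product.
If $n\ge i$, then $K(i,n+1)$ is the classifying space of $K(i,n)$, because
$\F(i)$ has no cohomology sheaves above degree $i$. Hence
$\Sigma B(i,n)=B(i,n+1)$, and
\[
\gr^1B(i,n)=\cS_i[n],\qquad\text{where }\ \cS_i=\colim_n B(i,n)[-n].
\]
For $n\ge2i$, the motive $B(i,n)$ is a direct sum of cells of weight $\ge i$,
by \cite[3.28]{V11} and \cite[3.2]{HKO}. Thus $\cS_i$ is a Tate motive, and so
is $B(i,n)/F^j$ for all $n\ge i$.

The proof of the next lemma is Suslin's rational contraction \cite{Suslin}.

\begin{lem}\label{effective}
If $n\ge i\ge1$, then $B(i,n)$ is 1-effective.
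\end{lem}

\begin{proof}
By the bar construction, we may assume that $n=i$. The space $K(i,i)$ is
$\mathbb A^1$-equivalent to the sheaf
$\mathbb F_{\ell,\mathrm{tr}}(\mathbb G_m^{\wedge i})$. This is a summand of
$G=\mathbb F_{\ell,\mathrm{tr}}(\mathbb G_m^i)$, killed by the endomorphism
$\pi$ which sets the first coordinate $x_1$ equal to 1. So it suffices to show
that $M(\pi)$ is the identity modulo 1-effective motives. In that quotient, dense
open immersions are invertible, by the Gysin triangle.

Consider triples $(U,\gamma,W)$, where $U$ is smooth, $\gamma\in G(U)$, and
$W\subset U\times\mathbb A^1$ is an open set containing $U\times\{0,1\}$, over
which $tx_1+1-t$ is invertible on the support of $\gamma$. The functor which
forgets $W$ is a fibration. Its fibers have terminal objects, since the support
is finite over $U$. Hence it is cofinal, and $\colim M(U)=M(G)$.

The projection $\colim M(W)\to\colim M(U)$ is invertible in the quotient, so
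its sections $t=0$ and $t=1$ agree there. Replacing $x_1$ by $tx_1+1-t$ defines
a natural element of $G(W)$, and hence a map $\colim M(W)\to M(G)$. Its
composites with the two sections are $M(\pi)$ and the identity.
\end{proof}

In the following lemma, $B$ is either $B(i,n)$ with $n\ge i$, or the reduced
chain algebra $\tilde C_*(\Omega^\infty E;\F)$ of a connective spectrum $E$.
In the second case $\gr^1B=C_*(E;\F)$.

\begin{lem}\label{def:delta}
Every homology class $\eta$ of $\gr^1B$ lifts to $F^1B/F^\ell B$. The boundary
$\delta\eta$ of such a lift, in the homology of $\gr^\ell B$, does not depend on
the lift.
\end{lem}

\begin{proof}
Let $\lambda$ be an integer generating $\F^\times$. Multiplication by $\lambda$
on the infinite loop space induces an endomorphism $\lambda_*$ of $B$, acting on
$\gr^j$ by $\lambda^j$. The operator $\prod_{j=2}^{\ell-1}(\lambda_*-\lambda^j)$
kills the homology of $F^2/F^\ell$, and is invertible on that of $\gr^1$ and of
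$\gr^\ell$. So the connecting maps from $\gr^1$ to $F^2/F^\ell$, and from
$F^2/F^\ell$ to $\gr^\ell$, are zero on homology.
\end{proof}

\section{Dividing by the Bott element}\label{sec:Bott}

From here until Theorem \ref{main} is proved, $k$ is generated by $\mu_{\ell^2}$ over its
prime field. It is finite or a totally imaginary number field, so
$K^M_w(k)/\ell=0$ for $w\ge3$.

The ideals $(\tau^j)$ of $\F[\tau]$ define a filtered non-unital algebra
$\fm^j=\F(-j)$ in $DM$. We will show that the map
$\tau_*:B(i-1,n)\to B(i,n)$, induced by $\tau:K(i-1,n)\to K(i,n)$, is divisible by
$\tau$ as a map of algebras.

For a pointed space $X$ with dualizable motive, $\tilde M(X)^\vee$ is a non-unital
algebra. For any non-unital algebra $B$, the algebra $\tilde M(S^1)^\vee\oo B$ is
the loop object $\Omega B$, with underlying motive $B[-1]$.

Let $L=(\mathbb A^3-0)/\mu_\ell$. By \cite[\S6]{RPO}, $\tilde M(L)^\vee$ is the
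sum of five cells $u,v,uv,v^2,uv^2$. Here $u\in H^{1,1}(L)$ is the class of the
covering, and $v=\beta u$. A chain of affine lines from $e_1$ to $\zeta^{\pm1}e_1$ in
$\mathbb A^3-0$ gives a pointed map $S^1\to L$ in the motivic homotopy category.
For the appropriate sign it pulls $u$ back to $\tau s$, where $s$ generates
$\tilde H^{1,0}(S^1)$.

\begin{lem}\label{lens}
The resulting algebra map $\tilde M(L)^\vee\to\Omega\F$ lifts to $\Omega\fm$.
\end{lem}

\begin{proof}
Set $B=\tilde M(L)^\vee$ and $R=\Omega(\F/\tau)$, where $\F/\tau$ is the algebra
$\F/\fm$. We must show that the composite $f:B\to R$ is null as a map of
non-unital algebras. By the Norm Residue Theorem,
\begin{equation}\label{eq:NRT}
\Hom(\F(-w)[-p],R)=
\begin{cases}K_w^M(k)/\ell,&p=w+1,\\ 0,&\text{otherwise.}\end{cases}
\end{equation}
Let $\mathcal E$ be the class of motives generated under colimits and extensions
by the $\F(-w)[-p]$ with $w\ge3$, or with $w=2$ and $p\le2$. By \eqref{eq:NRT},
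$\Map(Z,R)$ is contractible for $Z$ in $\mathcal E$. Since $\mathcal E$ is closed
under tensor products, resolving by free algebras shows that every algebra map to
$R$ from an algebra in $\mathcal E$ is null.

Let $P$ be the free non-unital algebra on $V=\F(-1)[-1]\oplus\F(-1)[-2]$, and map
it to $B$ by $(u,v)$. We have $f(u)=0$ by \eqref{eq:NRT}. The class $v$ pulls back
to $\beta(\tau)s$, and $\beta(\tau)$ is, up to sign, the class of $\zeta$ in
$k^\times/\ell$. This vanishes because $\mu_{\ell^2}\subset k$. Thus $f$ is null
on $P$, and it factors through the cofiber $B'$ of $P\to B$ in non-unital algebras.
It remains to show that $B'$ is in $\mathcal E$.

Let $Z$ be the cone of the map of motives $P\to B$. The motive $D_2V$ is the sum
of the cells $uv$ and $v^2$ and (if $\ell=2$) of cells $\F(-2)[-p]$ with $p\le3$.
So $Z$ is built from cells $\F(-2)[-p]$ with $p\le2$ and cells $\F(-w)[-p]$ with
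$w\ge3$, and it is in $\mathcal E$. Finally $B'\simeq Z\oo_{\F\oplus P}\F$ has a
bar filtration with quotients $Z\oo P^{\oo j}[j]$, all of which are in $\mathcal E$.
\end{proof}

\begin{prop}\label{divide}
For $n\ge i\ge\kappa\ge0$, the map $\tau^\kappa_*$ lifts to a filtered map
\[
\phi^\kappa:F^jB(i-\kappa,n)\longrightarrow\fm^{\kappa j}\oo F^jB(i,n).
\]
\end{prop}

\begin{proof}
By iteration, we may assume that $\kappa=1$. Multiplication by $u$ is a map of
infinite loop spaces $K(i-1,n-1)\to\Map_*(L,K(i,n))$. Evaluation induces a map of
non-unital algebras
\[
B(i-1,n-1)\to\tilde M(L)^\vee\oo B(i,n).
\]
Restricting along $S^1\to L$ gives the map $B(i-1,n-1)\to\Omega B(i,n)$ induced by
$\tau s$. Its adjoint, defined on $\Sigma B(i-1,n-1)=B(i-1,n)$, is $\tau_*$.
By Lemma \ref{lens}, the restricted map lifts to $\Omega(\fm\oo B(i,n))$.
So $\tau_*$ lifts to an algebra map $B(i-1,n)\to\fm\oo B(i,n)$.

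The target is the first term of the filtered algebra $\fm^j\oo F^jB(i,n)$.
The universal property of the adic filtration gives $\phi^1$, and shows that it
lifts the filtered map $\tau_*$.
\end{proof}

In particular, $\phi^\kappa$ takes $H_{p,w}(B(i-\kappa,n))$ to
$H_{p,w+\kappa}(B(i,n))$. On \'etale classes it agrees with $\tau^\kappa_*$.

\section{The stable generators}\label{sec:stable}

Let $\mathcal A_*$ be the dual of the topological Steenrod algebra. We write
$\xi_j$ ($j\ge1$) and $\alpha_j$ ($j\ge0$) for Milnor's generators \cite{Milnor},
of degrees $2\ell^j-2$ and $2\ell^j-1$. If $\ell=2$, they stand for $\zeta_j^2$ and
$\zeta_{j+1}$. Given $I$, write $a_j-a_{j+1}^*=2r_j+\epsilon_j$, with $a_{m+1}=0$,
and set
\[
\omega_I=\prod_{j\ge1}\alpha_{j-1}^{\epsilon_j}\,\xi_j^{r_j}.
\]
The $\omega_I$ form a basis of $\mathcal A_*$, and $|\omega_I|=|I|$. Up to sign, we obtain
$\omega_{I'}$ from $\omega_I$ by deleting $\alpha_0$ and lowering all indices by one
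(with $\xi_0=1$). The excess $e(I)$ counts 1 for each factor $\alpha_j$ and 2 for
each factor $\xi_j$. Let $h(I)$ be the number of factors other than $\alpha_0$, so
that
\begin{equation}\label{eq:excess}
e(I)\le2h(I)+\epsilon_1 .
\end{equation}

\begin{lem}\label{weights}
Form a list containing $\ell^j$ for each factor $\xi_j$ or $\alpha_j$ of $\omega_I$,
and infinitely many $1$'s. Then $w(I)$ is the sum of the $i$ largest terms of the
list, and $d(I)=(\ell-1)\max\{i-h(I),0\}$ for $I\neq\emptyset$.
\end{lem}

\begin{proof}
Let $\lambda_1\ge\lambda_2\ge\cdots$ be the list for $I'$, and set $h=h(I)$.
Then $\lambda_j=1$ for $j>h$, and the list for $I$ is
$\ell\lambda_1,\dots,\ell\lambda_h,1,1,\dots$. Moreover
\[
s_1=\sum_j(s_j-\ell s_{j+1})\ell^{j-1}=\lambda_1+\cdots+\lambda_h .
\]
By induction, $w(I')=\lambda_1+\cdots+\lambda_i$. If $h\ge i$, then $s_1\ge w(I')$
and $w(I)=\ell w(I')$. If $h<i$, then $w(I')=s_1+i-h$ and $w(I)=\ell s_1+i-h$.
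\end{proof}

The map $\tau^i:K(0,n)\to K(i,n)$ is an equivalence in the \'etale topology.
For $n\ge2i$ both motives are sums of cells, so it is an isomorphism on $H_*^\et$.
We use it to identify $H_*^\et(\cS_i)$ with $H_*^\et(\cS_0)=\mathcal A_*$.

\begin{lem}\label{cycles}
For $n\ge\max\{i,e(I)\}$, there is a class $\eta_I\in H_{n+|I|,w(I)}(B(i,n))$
whose image in $\cS_i[n]$ has \'etale class $\omega_I$.
\end{lem}

\begin{proof}
We use the maps $B\mu_\ell\to K(1,1)$ and $\mathbb P^\infty\to K(1,2)$. Both
sources have a homology class of bidegree $(2\ell^j,\ell^j)$ dual to $v^{\ell^j}$.
By Milnor's definition, the stable \'etale classes of these are $\alpha_j$ and
$\xi_j$, up to nonzero scalars. There are also classes of weight zero on $K(0,1)$ and
$K(0,2)$ which represent $\alpha_j$ and $\xi_j$.

Set $i_0=\min\{i,h(I)\}$. Represent $i_0$ factors of $\omega_I$ having the largest
indices by classes of the first kind, and the other factors by classes of weight
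zero. The cup product maps induce the product of $\mathcal A_*$, up to sign. They
therefore give a class on $K(i_0,e(I))$ representing a nonzero multiple of $\omega_I$. Its
weight is $w(I)-(i-i_0)$, by Lemma \ref{weights}. Suspend it to $B(i_0,n)$,
apply $\phi^{i-i_0}$, and rescale.
\end{proof}

We also write $\eta_I$ for the image of such a class in the homology of $\cS_i$,
or of a shift of $\cS_i$.

\begin{prop}\label{stable}
Over $\bar k$, $H_{*,*}(\cS_i)$ is a free $\F[\tau]$-module with basis the $\eta_I$.
\end{prop}

\begin{proof}
The module is a filtered colimit of free modules. So it is torsionfree, and
$H_{p,w}(\cS_i)$ embeds in $\mathcal A_p$. A class of weight $w$ on $K(i,n)$ pairs
to zero with $\theta_I$ if $w(I)<w$, as there is no cohomology in negative weights.
Since the $\St^I$ are a basis of the Steenrod algebra, the dimension of
$H_{p,w}(\cS_i)$ is at most the number of $I$ with $|I|=p$ and $w(I)\ge w$.
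The classes $\tau^{w(I)-w}\eta_I$ for these $I$ are linearly independent.
\end{proof}

\section{The first differential}\label{sec:delta}

We now compute the map $\delta$ of Lemma \ref{def:delta} in topology. For $\ell=2$
the formula is in \cite{KM}; we give an argument which works at all primes.
The Steenrod algebra acts on homology on the right.

\begin{prop}\label{KM}
Let $E$ be a connected spectrum and $\eta\in H_*(E)$. Then
\[
\delta\eta=\sum_{a\ge2}c_a\,\Q^{a-1}(\eta\cdot\St^a),
\]
where the $c_a$ are nonzero scalars depending only on $a$ and $|\eta|$, and the
sum runs over those $a$ with $a-1\ge|\eta\cdot\St^a|$.
\end{prop}

\begin{proof}
The map $\delta$ is additive, and natural for connective spectra. Applying this to the
diagonal $E\to E\vee E$, we see that $\delta\eta$ is primitive. By (Q2),
$\delta\eta=\sum\Q^{a-1}(\vartheta_{a}\eta)$ for unique natural maps
$\vartheta_a:H_{p+|\St^a|}(E)\to H_p(E)$, defined for $0\le p\le a-1$. By Yoneda's
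Lemma, each is the action of an element $\vartheta_{a,p}$ of the Steenrod algebra.
The homology suspension is a filtered map, so by (Q1) this element is independent of
$p$, up to sign.

If $E=\Sigma^\infty X$, every class of $\gr^1$ lifts to
$\tilde H_*(\Omega^\infty E)$, and $\delta=0$. So $\vartheta_{a,a-1}$ kills the
fundamental class of $K(\F,a-1)$, and it is a combination of $\St^I$ with $e(I)\ge a$.
For such $I$ we have $a_1\ge a$, so $|I|=|\St^a|$ forces $I=(a)$. Thus
$\vartheta_{a,p}$ is a multiple of $\St^a$.

To see that it is nonzero, take $E=\Sigma^{a-1}H\F$ with bottom class $z$.
Dyer--Lashof operations vanish on the reduced homology of $K(\F,a-1)$
\cite[I.6]{CLM}. So the class $\Q^{a-1}z$ of $F^\ell$ dies in $F^1$, and is
the boundary of a class of $F^1/F^\ell$. Its image in $\gr^\ell$ is therefore a
nonzero element of the image of $\delta$.
\end{proof}

\begin{cor}\label{leading}
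Let $E=\Sigma^nH\F$ with $n\ge1$, and suppose that $r=e(I)-n$ is positive. Then
\[
\delta\omega_I=c\,\Q_{r-1}\omega_{I'}+\sum_{j<r-1}\Q_j(v_j),
\qquad c\ne0,\quad v_j\in H_*(E).
\]
\end{cor}

\begin{proof}
The operation $\beta^\epsilon P^s$ is dual to $\alpha_0^\epsilon\xi_1^s$. If we
discard the other monomials in the left factor, Milnor's coproduct sends
$\alpha_0$ to $1\oo\alpha_0+\alpha_0\oo1$, and for $j\ge1$ it sends
\[
\xi_j\mapsto1\oo\xi_j+\xi_1^{\ell^{j-1}}\!\oo\xi_{j-1},\qquad
\alpha_j\mapsto1\oo\alpha_j+\xi_1^{\ell^{j-1}}\!\oo\alpha_{j-1}.
\]
Hence $\omega_I\cdot\St^a$ is zero for $a>a_1$, and is $\pm\omega_{I'}$ for $a=a_1$.
The corresponding term of Proposition \ref{KM} has lower index
$a_1-1-n-|I'|=r-1$. For smaller $a$ the class $\omega_I\cdot\St^a$ has larger degree,
so the lower index is smaller.
\end{proof}

Iterating the same calculation gives $\langle\St^I,\omega_I\rangle=\pm1$.

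\section{Motivic operations in every bidegree}\label{sec:main}

Fix $n\ge i\ge1$, and set $r(I)=e(I)-n$. When $r(I)>0$, let $\mathcal J(I)$ be the
set of sequences $J=(j_1,\dots,j_m)$, including the empty one, with
\[
0\le j_1\le\cdots\le j_m\le r(I)-2 .
\]
For such a $J$, let $p(I,J)$ be the degree of $\Q_Jz$ when $|z|=n+|I|$, as given by
\eqref{degree}. Set
\[
C_{I,J}=C\bigl(p(I,J),\,\ell^mw(I),\,\ell^md(I)\bigr).
\]

\begin{thm}\label{main}
Suppose that $\mu_{\ell^2}\subset k$ and $n\ge i\ge1$. There is a slice equivalence
to the motive of $K(i,n)$ from
\[
N=\bigotimes_{e(I)\le n}\Lambda\bigl(n+|I|,w(I)\bigr)\ \oo
\bigotimes_{\substack{e(I)>n\\ d(I)>0}}\ \bigotimes_{J\in\mathcal J(I)}C_{I,J}.
\]
Hence the $H^{*,*}$-module of all operations on $H^{n,i}$ is isomorphic to
$H^{*,*}(N)$.
\end{thm}

An infinite tensor product means the colimit of the finite ones along the summands
$\F$. By Lemma \ref{weights}, $N$ has only finitely many cells in each weight.

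For the proof we may assume that $k$ is as in Section \ref{sec:Bott}. Let
$M=\F\oplus B(i,n)$ be the motive of $K(i,n)$, with $F^0M=M$ and $F^jM=F^jB(i,n)$ for
$j\ge1$. Let $V$ be the vector space with basis the $\eta_I$, in degrees $n+|I|$.
By (F1) and Proposition \ref{stable}, over $\bar k$ we have
\begin{equation}\label{eq:gr}
H_{*,*}(\gr M)=\F[\tau]\oo H_*\Bigl(\bigoplus_j D_jV\Bigr).
\end{equation}

\begin{lem}\label{pairs}
If $r=r(I)>0$, then $M$ has a pair of type $(n+|I|,w(I),d(I))$, in filtrations 1 and
$\ell$. Over $\bar k$, its symbols are $\eta_I$ and a class $\chi_I$ satisfying
\[
\chi_I\equiv c\,\Q_{r-1}\eta_{I'}+\sum_{j<r-1}\Q_j(v_j)\pmod\tau,
\qquad c\ne0,\quad v_j\in V.
\]
\end{lem}

\begin{proof}
Write $p=n+|I|$, $w=w(I)$ and $\kappa=\max\{i-h(I),0\}$. By Lemma \ref{weights},
$d(I)=(\ell-1)\kappa$, and the class $\eta_I$ of $\cS_{i-\kappa}[n]$ has weight
$w-\kappa$. By Lemma \ref{def:delta}, it lifts to $F^1/F^\ell$ of $B(i-\kappa,n)$.
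The lift amounts to a map
\[
\F(w-\kappa)[p-1]\to F^\ell B(i-\kappa,n)
\]
together with a nullhomotopy in $F^1$. Apply $\phi^\kappa$ of Proposition \ref{divide}.
We get a map to $\fm^{\kappa\ell}\oo F^\ell M$, with a nullhomotopy in
$\fm^\kappa\oo F^1M$. Since $\fm^{\kappa\ell}\to\fm^\kappa$ is $\tau^{d(I)}$, this is a
pair of the required type.

Its first symbol has \'etale class $\omega_I$, so it equals $\eta_I$ over $\bar k$.
Its second symbol satisfies $\tau^{d(I)}\chi_I=\pm\delta\eta_I$. As $\delta$ commutes
with $\tau^i_*$, the \'etale class of $\chi_I$ is the class $\pm\delta\omega_I$ of
Corollary \ref{leading}. By \eqref{eq:gr}, $\chi_I$ is given by the same formula,
with $\eta$'s in place of $\omega$'s and with a power of $\tau$ on each basis element.
The power on $\Q_{r-1}\eta_{I'}$ is zero, because $\chi_I$ has weight
$w(I)+d(I)=\ell w(I')$.
\end{proof}

\begin{lem}\label{basis}
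Modulo $\tau$, the following elements form a basis of the space $\cP$ of {\rm(Q2)}:
\begin{enumerate}
\item[(a)] $\eta_I$, for $r(I)\le0$;
\item[(b)] $\Q_J\eta_I$, for $r(I)>0$ and $J$ nondecreasing with entries $\le r(I)-2$;
\item[(c)] $\Q_J\chi_I$, for $r(I)>0$ and $J$ nondecreasing with entries $\le r(I)-1$.
\end{enumerate}
\end{lem}

\begin{proof}
Order the standard basis elements $\Q_L\eta_I$ of each length lexicographically by $L$.
By Lemma \ref{pairs} and (Q3), the element $\Q_J\chi_I$ in (c) is a nonzero multiple of
$\Q_J\Q_{r(I)-1}\eta_{I'}$ plus strictly smaller basis elements. So it suffices to show
that these leading terms, together with (a) and (b), list the standard basis exactly
once.

The elements $\eta_I$ occur once in (a) or (b). Consider $\Q_J\Q_j\eta_{I_0}$, with
$(J,j)$ nondecreasing. It occurs in (b) exactly when $j\le r(I_0)-2$.
It is a leading term from (c) exactly when $I=(a,I_0)$ is admissible, where $a$ is
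determined by $r(I)=j+1$, that is, $a=n+|I_0|+j+1$. By Definition \ref{def:I},
admissibility means that $a\ge|I_0|+e(I_0)$, which says that $j\ge r(I_0)-1$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
If $e(I)\le n$, the powers of the class $\eta_I$ of Lemma \ref{cycles} give a filtered
map $\Lambda(n+|I|,w(I))\to M$.

Suppose that $e(I)>n$ and $J=(j_1,\dots,j_m)\in\mathcal J(I)$. Applying Theorem \ref{Kudo}(1)
repeatedly to the pair of Lemma \ref{pairs}, we obtain a pair with symbols
$\Q_J\eta_I$ and $\Q_{J^+}\chi_I$, where $J^+=(j_1+1,\dots,j_m+1)$.
Theorem \ref{Kudo}(2) then gives a filtered map $C_{I,J}\to M$. Its cells map to the
simple monomials in $\Q_J\eta_I$ and the $\Q_0^t\Q_{J^+}\chi_I$, $t\ge0$. As $J$ and $t$ vary,
these are exactly the elements (b) and (c) of Lemma \ref{basis}.

Multiply all these maps together, including those with $d(I)=0$. This gives a filtered
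map $f:\tilde N\to M$. Since $C(p,w,0)\simeq\F$, the underlying motive of $\tilde N$ is $N$.
The cells of $\gr\tilde N$ map to the simple monomials in the elements of Lemma
\ref{basis}. By (Q2), \eqref{eq:gr} and Nakayama's Lemma, $\gr f$ is an equivalence over
$\bar k$. It is a map of Tate motives, so each $\gr^jf$ is a slice equivalence over $k$,
by Lemma \ref{descent}.

Finally, $F^jM$ is $j$-effective by Lemma \ref{effective} and (F2). So is $F^j\tilde N$,
because the weight of each cell is at least its filtration. Therefore the cone of $f$ is
$j$-effective for every $j$.
\end{proof}

\begin{cor}\label{classify}
Suppose that $\mu_{\ell^2}\subset k$ and $n\ge i\ge1$. The module of operations on
$H^{n,i}$ is the direct sum of
\begin{enumerate}
\item the free $H^{*,*}$-module on the simple monomials in the $\theta_I$ with
$e(I)\le n$, and
\item the module $\cT$ of operations vanishing in \'etale cohomology. This has one
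summand $H^{*,*}/\tau^d$, generated in bidegree $(p,w)$, for each summand $Y(p,w,d)$ of $N$.
\end{enumerate}
The module $\cT$ is zero if and only if $n\ge2i-1$. If $n\le2i-3$, no power of $\tau$
annihilates it.
\end{cor}

The summands of $N$ are found by multiplying out. For $d\le d'$, the product
$Y(p,w,d)\oo Y(p',w',d')$ is the sum of $Y(p+p',w+w',d)$ and $Y(p+p'-1,w+w'+d',d)$.

\begin{proof}
The motive $N$ is the sum of $N_0=\bigotimes\Lambda$ and of objects $Y(p,w,d)$. The
cohomology of the latter is the $\tau$-power torsion submodule $\cT$ of $H^{*,*}(N)$, and
the quotient $H^{*,*}(N_0)$ is free, on generators having the same bidegrees as the
monomials $\mu$ in (1).

Over $\bar k$ the $\mu$ are independent in \'etale cohomology. Counting dimensions in each
bidegree, we see that they form a basis of $H^{*,*}(N_0)$. Those of weight $<j$ define a
map from $N_0$ to a finite sum of cells, whose cone is $j$-effective by Lemma
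\ref{descent}. So the $\mu$ form a basis over $k$ as well.

By \cite[3.5]{GW}, the \'etale cohomology of $K(i,n)$ is $H^*_\et(k)\oo H^*(K(\F,n))$.
The $\mu$ form a basis of it over $H^*_\et(k)$, since they do so after restriction to
$\bar k$. Thus the span of the $\mu$ injects into \'etale cohomology, while $\cT$ maps to zero.

If $d(I)>0$, then $e(I)\le2i-1$ by Lemma \ref{weights} and \eqref{eq:excess}. Equality
holds for $I=(2i-1)$. If $n\le2i-3$, then $\mathcal J(I)$ contains $(0,\dots,0)$ in every
length, for this $I$. This proves the last two assertions.
\end{proof}

\begin{cor}\label{nonzero}
Let $k=\bar k$ and $n\ge i\ge1$. If $e(I)>n$ and $d(I)>0$, then $\theta_I$ is in $\cT$ and
$\tau^{d(I)-1}\theta_I\ne0$.
\end{cor}

\begin{proof}
The \'etale image $\St^I\iota$ is zero. As $h(I)<i$, the operation $\theta_I$ is a
composite of Voevodsky's stable operations. So it factors through $\cS_i[n]$, where it takes
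the value $\pm1$ on $\eta_I$. Its restriction to the pair of Lemma \ref{pairs} therefore
generates the cohomology of $Y(n+|I|,w(I),d(I))$.
\end{proof}

\section{Motivic operations over an arbitrary field}\label{sec:any}

We now drop all assumptions on roots of unity.

\begin{thm}\label{anyfield}
Let $k$ be any field containing $1/\ell$, and suppose that $i\ge1$ and $n\ge2i-1$.
The operations on $H^{n,i}$ form a free $H^{*,*}$-module, with basis the simple monomials
in the $\theta_I$, $e(I)\le n$.

If $\ell$ is odd, the ring of operations is the tensor product of $H^{*,*}$ and the free
graded-commutative algebra on the $\theta_I$ such that $e(I)<n$, or $e(I)=n$ and $\epsilon_1=1$.
If $\ell=2$ and $n\ge2i$, it is the polynomial ring over $H^{*,*}$ on the $\theta_I$
with $e(I)<n$.
\end{thm}

\begin{proof}
The monomials of weight $<j$ define a map from $M=M(K(i,n))$ to a finite sum of cells.
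By Section \ref{sec:adic}, $F^jM$ is $j$-effective and $M/F^jM$ is a Tate motive. So the
map factors through $M/F^jM$, and its cone satisfies the first hypothesis of Lemma
\ref{descent}. Over $\bar k$ the cone has no cohomology in weights $<j$, by Corollary
\ref{classify}. Hence it is $j$-effective, which proves the first assertion.

If $e(I)=n$ and $\theta_I$ is not among the listed generators, then
$\St^I\iota=(\St^{I'}\iota)^\ell$. In this case $h(I)\ge i$ by \eqref{eq:excess}, so
$d(I)=0$. Thus $\theta_I$ and $\theta_{I'}^\ell$ have the same bidegree, and the same
\'etale image over $\bar k$. The proof just given used nothing else about the monomials, so
it applies to the monomials in the listed generators.
\end{proof}

\begin{rem}
This proves Conjecture 9.3 of \cite{GW}, without its hypothesis on roots of unity.
Indeed, if $s_j\ge w(a_{j+1},\dots,a_m)$ for one $j$, then by admissibility the same holds for all smaller
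$j$. So $\theta_I$ is the operation written there as $P^IP_V^J$. We read the
excess bound 4 printed in the conjecture as $n$, and we take the tail $J$ as long as its
condition (b) allows. Without the latter convention the proposed generators would be
dependent.
\end{rem}

\begin{rem}
For every $k$ and all $n\ge i\ge1$, the $w^{th}$ slice of $M$ is the sum of the cells of
weight $w$ in $N$. Indeed, it is a slice of the Tate motive $M/F^{w+1}M$. So it has the form
$V\oo\F(w)$, and $V$ may be computed over $\bar k$ by Theorem \ref{main}.
\end{rem}

\section{Operations on $H^{2,2}$}\label{sec:22}

We conclude with the first case in which torsion occurs. It is the case of
$H^2_\et(-,\mu_\ell^{\oo2})$, with motivic targets.

\begin{ex}\label{ex:22}
For $n=i=2$, the conditions $e(I)>2$ and $d(I)>0$ say that $\omega_I=\alpha_0\xi_j$ for some
$j\ge1$. Then $\theta_I=\beta P_V^{\ell^{j-1}}\cdots P_V^\ell P_V^1\iota$ and
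$\mathcal J(I)=\{\emptyset\}$. Thus
\[
N=N_0\oo\bigotimes_{j\ge1}C(2\ell^j+1,\ \ell^j+1,\ \ell-1),
\]
and $\cT$ is killed by $\tau^{\ell-1}$. The first torsion operation has bidegree
$(2\ell+1,\ell+1)$; over $\bar k$ it is $\beta P_V^1\iota$, by Corollary \ref{nonzero}.
The factor with $j=1$ contributes cells $\F(2\ell m)[2\ell m]$ for all $m$. These should be
compared with the divided powers in Vial's classification of operations on $K_2^M/\ell$ of
fields \cite{Vial}.
\end{ex}

\begin{prop}\label{sharp}
Suppose that $\zeta\in k$ but $\mu_{\ell^2}\not\subset k$. Then no nonzero operation
$H^{2,2}\to H^{2\ell+1,\ell+1}$ vanishes in \'etale cohomology. In particular, the module of
operations on $H^{2,2}$ is not isomorphic to $H^{*,*}(N)$.
\end{prop}

\begin{proof}
Consider the four operations $\beta^\epsilon P_V^1\beta^{\epsilon'}\iota$, of weight $\ell+1$,
and the simple monomials $\mu$ in $\iota$ and $\beta\iota$ of weight $\le\ell+1$. Each $\mu$
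has fewer than $\ell$ factors. By Corollary \ref{classify} and Example \ref{ex:22}, these
operations form a basis over $\bar k$ in weights $\le\ell+1$. The same holds over $k$, by
Lemma \ref{descent}. So an operation of bidegree $(2\ell+1,\ell+1)$ has the form
\[
t=c\,\beta P_V^1\iota+c'\,P_V^1\beta\iota+\sum c_\mu\mu,\qquad
c,c'\in\F,\quad c_\mu\in H^{*,*}.
\]
Suppose that $t$ vanishes in \'etale cohomology. Passing to $\bar k$ shows that $c'=0$.

Use $\tau$ to identify the \'etale cohomology in each weight with $H^*_\et(k)\oo H^*(K(\F,2))$.
The Bockstein in weight $q$ becomes $\beta_0+q\rho$. Here $\beta_0$ is the untwisted Bockstein,
and $\rho=\tau^{-1}\beta\tau\in H^1_\et(k)$ is nonzero because $\zeta$ is not an $\ell^{th}$ power.

We compare coefficients of $\iota^\ell$. This monomial does not occur in the image of any
$\mu$. The image of $P_V^1\iota$ is $\iota^\ell$ plus terms with coefficients in
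$H_\et^{>0}(k)$. Since $\beta_0$ vanishes on $H^{2\ell-1}(K(\F,2))$, the coefficient of
$\iota^\ell$ in $\beta P_V^1\iota$ is $(\ell+1)\rho=\rho$. Hence $c=0$.
The images of the $\mu$ are independent over $H_\et^*(k)$, and each $H^{p,q}(k)$ injects into
$H^p_\et(k)$. So $t=0$.
\end{proof}

\end{document}
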